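# A Siegel mass formula for bundles of arbitrary rank on a surface

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Sections 2 to 4 count semistable sheaves with large second Chern class on an arbitrary smooth projective surface $S$ over $\mathbb F_q$. The main result, Theorem 4.0.1, gives the normalized limit of the count as a product of zeta values, the same for every rank, determinant and polarization. It follows (Theorem 5.1.1) that the number of geometrically stable bundles of rank $r\ge2$, fixed determinant and discriminant $\Delta$ is
$$q^{\Delta-(r^2-1)\chi(\mathcal O_S)}\Big(\zeta_S^*(2)\,\zeta_S(3)\cdots\zeta_S(r)+O(q^{-\Delta^\theta})\Big)$$
for every $\theta<2/3$. Nothing is assumed about $q$ or the Kodaira dimension. Section 5 also shows that the restrictions of these bundles to a smooth curve become equidistributed.

For curves the corresponding statement is Siegel's formula, which Harder and Narasimhan [HN] used to compute Betti numbers. For surfaces it is the point-counting counterpart of the stabilization conjectures of Atiyah–Jones [AJ] and Coskun–Woolf [CW]. It would not follow from them, since for fixed $q$ the unstable cohomology also enters the trace formula. Rank one is due to Göttsche [Go]. Yoshioka [Y1, Y2] and Mozgovoy [Mo] found exact counts on the plane and on ruled surfaces. Coskun and Woolf proved stabilization in the Grothendieck ring for rational surfaces with $K_S\cdot H<0$. These results, and those for K3 and abelian surfaces, are reviewed in [Ma]. For an arbitrary surface, the closest published results I know are irreducibility [OG] and Li's computation of the first two Betti numbers in rank two [Li].

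The proof is an induction on the rank that counts sheaves with a section, as in Siegel [Si] and, for curves, Ghione–Letizia [GL]. On a surface the quotient by a section carries an obstruction space $\operatorname{Ext}^2$, whose contribution can be far larger than the main term. We show that, once degenerate extensions are removed, this contribution hardly varies with $c_2$. It may therefore be estimated at another value of $c_2$, where crude bounds suffice. The induction starts from the Riemann hypothesis for curves. A restriction estimate needed in positive characteristic is proved in the appendix.

## 2. Sheaves on a surface

### 2.1. Basic definitions and results

Let $S$ be a smooth, projective, geometrically connected surface over $\mathbb F_q$, of characteristic $p$, with canonical bundle $\omega$ and very ample divisor $H$. Let $Z_S(t)$ be its zeta function, and put
$$\zeta_S(s)=Z_S(q^{-s}),\qquad \zeta_S^*(2)=\lim_{t\to q^{-2}}(1-q^2t)Z_S(t).$$
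For a divisor class $c$ let $\deg c=c\cdot H/\sqrt{H^2}$, let $c^\perp$ be the component orthogonal to $H$, and let $\|c\|^2=(\deg c)^2-(c^\perp)^2$. A *curve* is an effective divisor $B$, possibly zero; it satisfies $\|B\|=O(\deg B)$. Lengths on $S$ are dimensions over $\mathbb F_q$. We write $E\omega$ for $E\otimes\omega$ and $x_+$ for $\max(x,0)$.

The *class* $v=(r,L,\chi)$ of a sheaf consists of its rank, determinant and Euler characteristic. The class $v+n$ has $\chi$ raised by $n$. Put
$$d=\deg L,\quad \mu=d/r,\quad \Delta=2rc_2-(r-1)c_1^2,\quad g=\frac{d^2-\Delta}{2r}=\mathrm{ch}_2+\frac{\|c_1^\perp\|^2}{2r}.$$
Then
$$\chi(v,v)=r^2\chi(\mathcal O)-\Delta,\qquad g(v_1+v_2)\le g(v_1)+g(v_2).\tag{1}$$
*Semistable* means torsion-free and slope semistable. Implied constants may depend on $S$, $H$, the ranks, and earlier implied constants. The following is due to Langer [L1, §§2–4], [L2, §3]; part (c) also uses [RR].

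**Theorem 2.1.1.** *Over an algebraically closed extension of $\mathbb F_q$:*

(a) *Semistable sheaves of a given class form a bounded family. They satisfy $\Delta\ge-O(1)$, that is, $g\le\mu d/2+O(1)$.*

(b) *If $E$ is torsion-free of rank $r$ and $\mu_{\max}(E)\le\mu$, where $\mu\ge0$, then $h^0(E)\le r\mu^2/2+O(\mu+1)$.*

(c) *If $E_1,\dots,E_n$ are semistable bundles, the $e$-th Frobenius pull-back of $\bigotimes E_i$ has $\mu_{\max}\le p^e(\sum\mu(E_i)+O(1))$.*

(d) *A bundle on a smooth curve has a Frobenius pull-back with strongly semistable Harder–Narasimhan quotients. A torsion-free sheaf on a smooth fibred surface that is strongly semistable on the generic fibre has $\Delta\ge0$.*

By (b), there are at most $q^{b^2/2+O(b+1)}$ curves of degree at most $b$, uniformly under extension of $\mathbb F_q$. For a torsion-free sheaf $E$, a curve $D$ and a line bundle $\Lambda$,
$$\hom(E,\Lambda|_D)=\hom(E,\mathcal O_D)+O((\|\Lambda\|+1)\deg D).\tag{2}$$
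To see this, write $\Lambda$ as a difference of very ample divisors over $\overline{\mathbb F}_q$ that meet $D$ properly and avoid the singular points of $E$.

For a function $\phi$ of isomorphism classes define
$$\int_v\phi=q^{\chi(v,v)}\sum_E\frac{\phi(E)}{\#\operatorname{Aut}E},$$
the finite sum being over semistable $E$ of class $v$. It is invariant under twisting by line bundles. The part coming from locally free $E$ is denoted $\int_v^{\rm lf}$.

Let $m$ be a large parameter. A class has *size $m$* if $\|c_1\|=O(m)$ and $\chi=O(m^2)$. We write $X\lesssim Y$ for $X\le q^{O(m^{5/4})}Y$.

### 2.2. Finite quotients

For a closed point $x$ write $Q=q^{\deg x}$. By Yoshioka [Y1, Theorem 0.4], and Göttsche [Go] for $r=1$, the finite quotients of a rank $r$ bundle have generating series
$$\prod_x\prod_{i\ge1}\prod_{j=1}^r(1-Q^{ri-j}t^{i\deg x})^{-1}=\prod_{i\ge1}\prod_{j=1}^rZ_S(q^{ri-j}t^i).\tag{3}$$
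The factor at $x$ counts the quotients supported at $x$. In particular a bundle has $O(q^{(r+1)n})$ subsheaves of colength $n$. Passing to $G=E^{\vee\vee}$ gives
$$\int_v\phi=\sum_{n\ge0}q^{-2rn}\int^{\rm lf}_{v+n}\ \sum_{E\subset G\text{ of colength }n}\phi(E).\tag{4}$$

### 2.3. Finite subschemes of a curve

**Lemma 2.3.1.** *Let $C$ be any curve of degree $O(m)$, and let $t_0=q^{-1}\exp(-m^{-3/4})$. Then $\sum_{Z\subset C}t_0^{\operatorname{len}Z}\lesssim1$. Hence $C$ has $\lesssim q^\ell$ subschemes of length $\ell=O(m^2)$.*

*Proof.* Let $x$ be a point of multiplicity $a=a_x$ on $C$, and let $f\in R=\mathbb F_Q[[X,Y]]$ be a local equation. The *type* of an ideal $I$ is the partition $\lambda$ describing $R/I$ as an $\mathbb F_Q[[X]]$-module. If $\lambda$ has $k$ parts, there are $Q^{|\lambda|-k}$ ideals of type $\lambda$; compare [ES]. Indeed, let $\lambda'$ be the conjugate partition and $I'=(I:X)$. Then $I=XI'+(h)$, where $h\in I'$ is congruent to $Y^{\lambda_1'}$ modulo $X$. Given $I'$, there are $Q^{\lambda_2'}$ choices of $h$ modulo $XI'$, and the count follows by induction.

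Suppose $a\le Q/8$. We may choose coordinates in which $f$ is a Weierstrass polynomial of degree $a$ in $Y$. The substitutions $Y\mapsto Y+c$, with $c\in X\mathbb F_Q[[X]]$, preserve type. There is an $\mathbb F_Q[[X]]$-linear map $R/I\to\mathbb F_Q[[X]]/X^{\lambda_1}$ sending $1$ to $1$. So $f(X,Y+c)\in I$ forces a monic polynomial of degree $a$ in $c$ to vanish modulo $X^{\lambda_1}$. Then $c$ agrees to order $\lambda_1/a$ with one of $a$ roots, which has probability at most $aQ^{1-\lambda_1/a}$. Summing over $\lambda$ with $\lambda_1=n$,
$$\sum_{f\in I\ne R}\frac1{\#(R/I)}\le\sum_{n\ge1}\min(1,Q^{2-n/a})\,Q^{-1}(1-Q^{-1})^{-n}=O(a/Q).$$

Push $C$ forward by a finite map $S\to\mathbb P^2$. The Schwartz–Zippel lemma with multiplicities [DKSS] gives $\sum_{\deg x=j}a_x=O(mq^j/j)$. The points with $a_x\le Q/8$ therefore contribute $O(m\log m)$ to the logarithm of our series.

There are $O(\min(m,q^{2j}))$ remaining points of degree $j$, so $\sum1/Q=O(m^{1/2})$ over them. By (3), each contributes $O(m^{3/4}/Q)$ to the logarithm. ∎

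## 3. The Harder–Narasimhan stratification

### 3.1. Filtered sheaves

Let $v$ have size $m$. Consider decompositions $v=v_1+\dots+v_n$ into classes of semistable sheaves with slopes $\mu_1\ge\dots\ge\mu_n$, all $O(m)$. By Theorem 2.1.1(a) and the definition of $g$, every $v_i$ has size $m$. So there are $m^{O(1)}$ such decompositions.

**Lemma 3.1.1.** *For functions $\phi_i\ge0$, the sum over filtered sheaves with semistable quotients $E_i$ of class $v_i$ satisfies*
$$q^{\chi(v,v)}\sum\frac{\prod\phi_i(E_i)}{\#\operatorname{Aut}}\le q^{\Xi+O(m)}\prod_i\int_{v_i}\phi_i,\qquad \Xi=rg-\sum_ir_ig_i-\sum_{i<j}d_id_j.$$

*Proof.* The groupoid of extensions of $A$ by $A'$ has mass $q^{\operatorname{ext}^2(A,A')-\chi(A,A')}$. For $i<j$ we have $\operatorname{ext}^2(E_j,E_i)=\hom(E_i,E_j\omega)=O(1)$, by Theorem 2.1.1(b),(c). This gives the bound with exponent $\sum_{i<j}\chi(v_i,v_j)+O(1)$. The Euler form is symmetric up to $O(m)$, so by (1) this exponent is $\Xi+O(m)$. ∎

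### 3.2. Sections

For a non-zero section $s$ of $E$, let $\operatorname{div}s$ be its divisor of zeros in $E^{\vee\vee}$. We call $s$ *saturated* if $E/s$ is torsion-free, or equivalently if $\operatorname{div}s=0$.

**Proposition 3.2.1.** *Let $v$ have size $m$.*

(a) $\int_v1\lesssim1$ *and* $\int_v\#\{s\ne0\}\lesssim q^{g}$.

*If $r\ge2$ and $\mu\ge0$, then in the second integral:*

(b) *the saturated $s$ with $E/s$ unstable contribute $\lesssim q^{rg_+-\mu^2/4}$;*

(c) *the $s$ with $\deg\operatorname{div}s\ge b$ contribute $\lesssim q^{g-\mu b/2}$;*

(d) *the $E$ with $\operatorname{len}(E^{\vee\vee}/E)\ge n$ contribute $\lesssim q^{g-n/4}$.*

*Proof.* In rank one, (a) follows from (3), Theorem 2.1.1(b) and Lemma 2.3.1. We use induction on $r\ge2$. There are no non-zero sections unless $\mu\ge0$.

*Saturated sections.* Let $F=E/s$ have Harder–Narasimhan quotients $F_1,\dots,F_n$. The extensions of $F$ by $\mathcal O$ have mass $q^{h^0(F\omega)-\chi(F\omega)}$, and $h^0(F\omega)\le\sum h^0(F_i\omega)$. By Lemma 3.1.1 and induction, each type of $F$ contributes $\lesssim q^{g+\Psi}$, where
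$$\Psi=(r-1)g-\sum r_ig_i+\sum(g_i)_+-\sum_{i<j}d_id_j.$$
If $n=1$, then $g_1\ge g$ and so $\Psi\le g_+$.

Let $n\ge2$. We have $\mu_i\ge\mu$ and $\sum r_i(\mu_i-\mu)=\mu$, so $\mu_i\le3\mu/2$ for $i\ge2$. The inverse image $E_1\subset E$ of $F_1$ has all its slopes in $[0,\mu]$. Put $g_1'=g(E_1)$, and $g_i'=g_i$ for $i\ge2$. By (1) and Theorem 2.1.1(a),
$$g\le\sum g_i',\qquad g_i'\le g_i,\qquad g_i'\le\tfrac34\mu d_i+O(1).$$
Choose $j$ with $r_j$ largest among the indices with $g_j<0$. Then
$$\sum_{g_i<0}r_i|g_i|\le r_j\Big(\tfrac34\mu\sum_{i\ne j}d_i-g\Big)+O(1),\qquad \sum_{i<i'}d_id_{i'}\ge r_j\mu\sum_{i\ne j}d_i.$$
Hence $\Psi\le(r-1)g_+-\mu^2/4+O(1)$. This bound is immediate if no $g_j$ is negative. We have proved (b), and also the bound $\lesssim q^g$ for saturated sections when $g\le O(m)$.

*Bundles.* A section of a bundle $E$ with divisor $B$ of degree $b\le\mu$ is a saturated section of $E(-B)$. There are $\lesssim q^{b^2/2}$ choices of $B$, and
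$$g(v(-B))+b^2/2=g-r\mu b+(r+1)b^2/2\le g-\mu b/2.\tag{5}$$
This gives the second bound in (a) for bundles with $g\le O(m)$.

Any class of size $m$ containing a semistable sheaf can be twisted so that $\|c_1^\perp\|=O(1)$, $H^2$ vanishes, and $1\le\chi\le O(m)$. Every bundle then has a non-zero section, so $\int_v^{\rm lf}1\lesssim1$.

For larger $g$, write $E=E_0(jrH)$ with $j\ge0$, where $\mu(E_0)$ exceeds the threshold of Proposition A.0.1 by $O(1)$. Then $g(E_0)=O(m)$ and $h^1(E)\le h^1(E_0)$. It follows that $h^0(E)\le h^0(E_0)+g+O(m)$. This proves (a) for bundles, and (5) then gives (c) for bundles.

*Torsion-free sheaves.* In (4) there are $O(m^2)$ non-zero terms, and $g(v+n)=g+n$. By (3), the term of colength $n$ carries a factor $O(q^{(2-r)n})$ relative to the bounds just proved. This gives (a) and (c), and also (d) if $r\ge3$.

For $r=2$, it suffices to show that a bundle $G$ with a section $s\ne0$ has at most $q^{11n/4+O(m)}$ subsheaves of colength $n$ containing $s$. Evaluate their generating series at $t=q^{-11/4}$. By (3), the factor at $x$ is $1+O(Q^{-5/2})$ if $s(x)\ne0$, and $1+O(Q^{-7/4})$ otherwise. The zeros of $s$ consist of a curve $B$ of degree $O(m)$ and singular points of $F=G(-B)/s$. The latter number at most $g(F^{\vee\vee})-g(F)=O(m^2)$. Thus $\sum Q^{-7/4}=O(m)$ over the zeros, using Cauchy–Schwarz for the isolated ones. ∎

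### 3.3. Extensions

Let $F$ be semistable of positive slope, and put $W(F)=\operatorname{Ext}^1(F,\mathcal O)$. By Serre duality,
$$\#W(F)=q^{-\chi(F\omega)}\,\#H^0(F\omega).\tag{6}$$
Each $\eta\in W(F)$ defines a sheaf $E_\eta$ with a saturated section.

For $\deg B<\mu(F)$, the classes killed by an equation of $B$ form the subspace $W_B(F)=\operatorname{Hom}(F,\mathcal O_B(B))$. When $\deg(B+B')<\mu(F)$, we have $W_B\cap W_{B'}=W_{\gcd(B,B')}$. So a class killed by a curve of degree $b=o(\mu(F))$ is killed by a least such curve, its *polar divisor* $\operatorname{pol}\eta$. We call $\eta$ *$b$-small* if it is killed by a curve of degree at most $b$. In that case $E_\eta$ is unstable, because it maps non-trivially to $\mathcal O(\operatorname{pol}\eta)$.

**Proposition 3.3.1.** *Let $w$ have size $m$, slope $M\asymp m$, and $\|c_1^\perp\|^2=O(m)$. Let $b=o(m)$. Then*

(a) $\int_w\#\{\eta:E_\eta\text{ semistable}\}\lesssim q^{-\chi(w)}$;

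(b) $\int_w\#\{\eta:E_\eta\text{ unstable},\ \eta\text{ not }b\text{-small}\}\lesssim q^{O(|\chi(w)|)-Mb/4}$.

*Proof.* The class $v=w+[\mathcal O]$ satisfies $g=\chi(w)+O(m)$ and
$$\chi(v,v)-\chi(v)=\chi(w,w)+\chi(w\omega).\tag{7}$$
So (a) follows from Proposition 3.2.1(a).

For (b), let $E_1,\dots,E_n$ be the Harder–Narasimhan quotients of $E_\eta$. Since $F$ is semistable, $\mu_1\le M$ and the section has non-zero image in $E_n$. Also $\sum r_i(M-\mu_i)=M$. Hence
$$\mu_i\ge M/2\quad(i<n),\qquad d_n\ge(r_n-1)M.$$
If $d_n\le b$, then $r_n=1$ and $\eta$ is $b$-small. So we may assume $d_n>b$.

Put $\rho_i=r_i$ for $i<n$, and $\rho_n=r_n-1$. By Lemma 3.1.1 and Proposition 3.2.1(a), the contribution of this type has exponent
$$O(|g|)+\Xi+g_n+\sum_{i<n}(g_i)_+\le O(|g|)+\sum_{g_i<0}\rho_i|g_i|-\sum_{i<i'}d_id_{i'}.$$
If no $g_i$ is negative, we are done. Otherwise choose $j$ with $g_j<0$ and $\rho_j$ largest. By (1) and Theorem 2.1.1(a), the exponent is at most
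$$O(|g|+1)-\sum_{i\ne j}d_i\,(d_j-\rho_j\mu_i/2).$$
Every term of the sum is non-negative. If $j=n$, the term $i=1$ is at least $Md_n/4$. If $j<n$, the term $i=n$ is at least $Md_n/4$. ∎

## 4. The mass formula

This section is devoted to the following result.

**Theorem 4.0.1.** *Let $r\ge1$ and $\theta<2/3$. For classes $v$ of rank $r$ with $\Delta\to\infty$,*
$$\int_v1=\frac{q^{\chi(\mathcal O)}}{q-1}\,\zeta_S^*(2)\prod_{i\ge3}\zeta_S(i)+O(q^{-\Delta^\theta}).$$

### 4.1. Variation of the second Chern class

Let $5/4<\gamma<4/3$. A class $v$ and a curve $D$ are *admissible* at scale $m$ if
$$\mu(v)\asymp m,\qquad \|c_1^\perp\|+\deg D=O(m^{\gamma-1}),\qquad \chi(v)=O(m^\gamma).$$
A quantity is *negligible* if it is $O(q^{-m^{\gamma'}})$ for every $\gamma'<4/3$.

For a function $\phi$ of the isomorphism class of $(E,s)|_D$, put
$$P(v,\phi)=q^{-\chi(v)}\int_v\sum_{s\ne0}\phi,$$
and let $P^{\rm sat}$ be the part from saturated sections. Let $\bar\phi(F|_D)$ be the average of $\phi$ over $\operatorname{Ext}^1_D(F|_D,\mathcal O_D)$.

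**Proposition 4.1.1.** *For every $\gamma$ and every admissible $(v,D)$ of rank $r$, the following are negligible, uniformly in $\phi$.*

(a) $\int_v\phi-\int_{v+1}\phi$, *for $\phi$ a function of $E|_D$, with $|\phi|\le1$ if $r=1$ and $|\phi|\le\#\operatorname{Hom}(E,\mathcal O_D)$ if $r\ge2$.*

(b) $P^{\rm sat}(v,\phi)-\int_w\bar\phi$, *for $r\ge2$, $|\phi|\le1$ and $w=v-[\mathcal O]$.*

(c) $P(v,\phi)-P(v+1,\phi)$, *for $r\ge2$ and $|\phi|\le1$.*

We prove (a)$_1$ and (b)$_2$ directly, and then the implications
$$\text{(a)}_{r-1},\text{(b)}_r\Rightarrow\text{(c)}_r\Rightarrow\text{(a)}_r,\qquad \text{(a)}_r,\text{(c)}_r\Rightarrow\text{(b)}_{r+1}.$$
Since $\gamma$ may be increased, an error $O(q^{-m^\gamma})$ suffices in each case. Fix $\gamma<\gamma_1<\gamma_2<4/3$ and set
$$u=\lfloor m^{\gamma_1}\rfloor,\qquad b=m^{\gamma_2-1}.$$
Thus $m^\gamma=o(u)$ and $u=o(mb)$. A negligible quantity stays negligible when multiplied by $q^{O(mb)}$. A curve is *small* if its degree is at most $b$, and an extension class is *small* if it is $b$-small. There are $q^{o(m^{2/3})}$ curves of degree $O(b)$.

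*Proof of (a)$_1$.* Write $E=I_Z\otimes L$, and separate the part of $Z$ supported on $D$. The series $\sum_Z\phi\,t^{\operatorname{len}Z}$ is (3) times a factor that is $\exp(O(\deg D))$ on $|t|\le q^{-7/4}$. By the Lang–Weil estimate, the only pole of (3) in that disc is the simple pole at $q^{-2}$. Multiply by $1-q^2t$ and apply Cauchy's estimate. Taking $D=0$, this also proves Theorem 4.0.1 for $r=1$. ∎

### 4.2. Poisson summation

Let $\phi$ and $w$ be as in (b), and let $F$ be semistable of class $w$. The dual of $\operatorname{Ext}^1_D(F|_D,\mathcal O_D)$ is $H^0(F\omega(D)|_D)$. Let $\hat\phi$ denote the Fourier coefficients of $\phi$, so that $|\hat\phi|\le1$ and $\hat\phi(0)=\bar\phi$.

By Serre duality, the annihilator of the image of $W(F)$ is the image of $H^0(F\omega(D))$. The kernel of this last restriction map is $H^0(F\omega)$. Together with (6), this gives
$$\sum_{\eta\in W(F)}\phi(\eta|_D)=q^{-\chi(F\omega)}\sum_{f\in H^0(F\omega(D))}\hat\phi(f|_D).$$

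For small $B$, put $\phi_B(F)=\sum_{\operatorname{pol}\eta=B}\phi(\eta|_D)$. Each $E_\eta$ in this sum is the fibre product of $F$ and $\mathcal O(B)$ over $\mathcal O_B(B)$. So $\phi_B$ depends only on $F|_{D+B}$, and $|\phi_B|\le\#W_{D+B}$. Define
$$R(F)=\sum_{\eta\text{ not small}}\phi(\eta|_D)-q^{-\chi(F\omega)}\bar\phi(F).$$
Then
$$R(F)=q^{-\chi(F\omega)}\sum_{f\ne0}\hat\phi(f|_D)-\sum_{B\text{ small}}\phi_B(F).\tag{8}$$

By (7) and Propositions 3.2.1(b) and 3.3.1(b), statement (b) follows once we show
$$\int_wR=O(q^{-u/2}).\tag{9}$$
For the class $w+u$, Propositions 3.2.1(a) and 3.3.1 already give
$$\int_{w+u}|R|=O(q^{-u/2}).\tag{10}$$

*Proof of (b)$_r$ for $r\ge3$.* The first term of (8) integrates to $P(w\omega(D),\hat\phi)$ times a factor $q^{O(m^\gamma)}$ that is independent of $\chi(w)$. Apply (c)$_{r-1}$ to it. Apply (a)$_{r-1}$ and (2) to each $\phi_B$. After $u$ steps we find that $\int_wR-\int_{w+u}R$ is negligible. So (10) implies (9). ∎

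### 4.3. Rank two

*Proof of (b)$_2$.* Take $m=\mu(v)$. Now $F=I_Z\otimes L$, where $Z$ has length $\ell=2m^2+O(m^\gamma)$, and $\int_w$ is a constant times $q^{-2\ell}\sum_Z$. Put
$$\Lambda=L\omega(D),\qquad y=m^{2/3},\qquad N=m^2/\log m.$$
Note that $h^0(\Lambda)\le\ell+O(m^\gamma)$ and $\chi(L\omega)=\ell+O(m^\gamma)$.

A closed point is *free* if it has degree at least $y$ and lies on no small curve. Write $Z=Z_0\sqcup Z_1$, where $Z_1$ consists of the free points at which $Z$ is reduced. Call $Z$ *rich* if $\operatorname{len}Z_1\ge N$, and *poor* otherwise.

*Step 1: curves in $|\Lambda|$.* Call $C\in|\Lambda|$ *good* if it is the sum of a geometrically integral curve $C'$ and a small curve. Any other $C$ is of one of two kinds:

- a sum of two curves of degree greater than $b$;
- a small curve plus the conjugates of a curve over $\mathbb F_{q^e}$ of degree at most $(\deg\Lambda)/e$, with $e\ge2$.

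The count of curves in §2.1 shows that at most $q^{\ell-mb}$ curves are not good. By Lemma 2.3.1, they contribute $q^{-mb+O(m^\gamma)}$ to each normalized sum below, and we discard them.

*Step 2: poor subschemes.* We claim that $q^{-2\ell}\sum_{Z\text{ poor}}|R|=O(q^{-u})$. By Proposition 3.3.1(b), it suffices to bound two counts by $q^{2\ell-2u}$: the poor $Z$, and the pairs $(Z,\eta)$ with $Z$ poor and $E_\eta$ semistable.

Let $\sigma(Z)$ be the total degree of those closed points of $Z_0$ that are free or have degree less than $y$. The other points of $Z_0$ have degree at least $y$ and lie on small curves; call these *special*.

Suppose first that $\sigma(Z)<N$. There are at most $q^{1.1j}$ special points of degree $j$. Evaluate (3) at $t=q^{-5/4}$, with an extra weight $Q^{-1}$ for each non-special point of the support. The product is $O(1)$, so there are $O(q^{5\ell/4+2N})$ such poor $Z$. If some $E_\eta$ is semistable, then by Theorem 2.1.1(b),
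$$h^0(F\omega)\le h^0(E_\eta\omega)+O(1)\le m^2+O(m).$$
By (6), the number of pairs is at most $q^{7\ell/4+o(\ell)}$.

Suppose next that $\sigma(Z)\ge N$. By (6), it suffices to count pairs $(Z,f)$ with $f\in H^0(I_Z\Lambda)$. We use Rankin's trick, with the weight $2^{\sigma(Z)/y}$. This weight at most squares the local factor at a point of degree less than $y$. At a free point it multiplies the terms from non-reduced $Z$ by at most $Q^{1/4}$.

For $f=0$ take $t=q^{-2}\exp(-1/m)$. The non-reduced terms at a point are $O(Q^{-3})$, so the weighted series is $m^{O(1)}$.

For $f$ defining a good curve take $t=t_0$. The non-reduced terms are $O(Q^{-2})$ at a free point where $C'$ is smooth. They are $O(m/Q)$ at each of the $O(m^2)$ free singular points, where $Q\ge q^y$. So the weighted series is $\lesssim1$ by Lemma 2.3.1.

Altogether there are at most $q^{2\ell+O(m^\gamma)}2^{-N/y}$ pairs. This proves the claim.

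*Step 3: rich subschemes.* Fix $Z_0$ of length $\ell_0\le\ell-N$. For $X$ equal to $S$ or a curve, let $n_X(j)$ be the number of possible $Z_1\subset X$ of length $j$, divided by $q^{j\dim X}$.

Let $X$ be $S$ or a good curve. By the estimates of Weil and Lang–Weil, the number of free points of degree $i\ge y$ on $X\setminus Z_0$ is
$$q^{i\dim X}i^{-1}\big(1+O(q^{-i/3})\big).$$
Here we use that $C'$ has arithmetic genus $O(m^2)$, and that there are $q^{o(y)}$ small curves. For $|z|\le\exp(1/y)$, the Euler product therefore gives
$$(1-z)\sum_jn_X(j)z^j=\exp\Big(-\sum_{i<y}z^i/i+O(1)\Big).$$
By Cauchy's estimate,
$$|n_X(j)-n_X(j-1)|\le m^{O(1)}\exp(-j/y).\tag{11}$$

The scheme $Z_1$ meets neither $D$ nor any small curve, so it affects neither $\hat\phi$ nor $\phi_B$. By (8), the quantity $\rho(Z_0,j)=q^{-2(\ell_0+j)}\sum_{\operatorname{len}Z_1=j}R$ equals
$$q^{-\chi(L\omega)-\ell_0}\sum_{0\ne f\in H^0(I_{Z_0}\Lambda)}\hat\phi(f|_D)\,n_{\{f=0\}}(j)\ -\ q^{-2\ell_0}\sum_B\phi_B(I_{Z_0}L)\,n_S(j).$$
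By Lemma 2.3.1 and (6), the absolute values of the coefficients of the $n_X(j)$, summed over all $Z_0$, total at most $q^{O(m^\gamma)}$. So (11) gives
$$\sum_{Z_0}\rho(Z_0,\ell-\ell_0)=\sum_{Z_0}\rho(Z_0,\ell-u-\ell_0)+O(q^{-u}).$$
The left side is the contribution of the rich $Z$. The right side is $O(q^{-u/2})$ by (10). This proves (9). ∎

### 4.4. From sections to sheaves

*Proof of (c)$_r$.* By (a)$_{r-1}$ and (b)$_r$, the statement holds for $P^{\rm sat}$.

Given $(E,s)$ with $\operatorname{div}s=B$, put $E_1=E+\mathcal O(B)\subset E^{\vee\vee}$. Then $s$ comes from a saturated section $s_1$ of $E_1(-B)$. Conversely, given $(E_1,s_1)$, the possible $E$ are the subsheaves of finite colength that contain $s$ and satisfy $E+\mathcal O(B)=E_1$. They all contain $E_1(-B)$.

Let $N_{B,n}$ be the number of these subsheaves of colength $n$, and let $\phi_{B,n}$ be the sum of $\phi$ over them. Both depend only on $(E_1,s_1)|_{D+B}$. Keep the terms with
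$$B\text{ small},\qquad n\le u,\qquad N_{B,n}\le q^{(r+2)u}.$$
By (3), a discarded pair has $\deg B>b$ or $\operatorname{len}(E^{\vee\vee}/E)>u$. These pairs contribute $O(q^{-u/5})$, by Proposition 3.2.1(c),(d).

What remains is a combination of the numbers $P^{\rm sat}((v+n)(-B),\cdot)$. Its coefficients and test functions are bounded by $q^{O(mb)}$ and do not depend on $\chi(v)$. The statement for $P^{\rm sat}$ now gives (c). ∎

*Proof of (a)$_r$ for $r\ge2$.* Twist by a multiple of $H$ so that $u\le\chi(v\omega)\le2u$. By (2), we then have $|\phi|\le q^{O(m)}\#W_D(E)$.

Call $E$ *ordinary* if $W(E)$ is killed by a curve $B_E$ of degree at most $4b$. We claim that $E$ is ordinary whenever more than half of $W(E)$ is small. Every class is then a sum of two small classes, so its polar divisor has degree at most $2b$. Let $B_E$ be the least common multiple of the polar divisors. Each component of $B_E$ occurs with full multiplicity for at least half of the classes. Averaging degrees gives $\deg B_E\le4b$.

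By the claim and Proposition 3.3.1, the sheaves that are not ordinary contribute $O(q^{-2u/3})$ to $\int_v\#W$.

Let $\operatorname{m\ddot ob}$ be the Möbius function on curves, and put
$$\nu_B(E)=\sum_{B'\le B}\frac{\operatorname{m\ddot ob}(B-B')}{\#W_{D+B'}(E)}.$$
Then $\phi\nu_B$ is a function of $E|_{D+B}$, bounded by $q^{O(m)}$ when $\deg B\le4b$. For ordinary $E$, the space $W_{D+B'}$ depends only on $\gcd(B',B_E)$. So $\nu_B$ vanishes unless $B\le B_E$, and $\sum_{\deg B\le4b}\nu_B=1/\#W$. Using (6),
$$\int_v\phi=\sum_{\deg B\le4b}\int_v\phi\nu_B\,\#W+O(q^{-u/2})=\sum_{\deg B\le4b}P(v\omega,\phi\nu_B)+O(q^{-u/2}).$$
The same formula holds for $v+1$, and (c)$_r$ applies. This completes the proof of Proposition 4.1.1. ∎

### 4.5. The limit

Every class with large $\Delta$ has a twist that is admissible at scale $\sqrt\Delta$. By Proposition 4.1.1(a), $\int_v1$ therefore converges for fixed $r$ and $L$, at the rate stated in Theorem 4.0.1. The convergence is uniform in $L$, because $\operatorname{Pic}S/r\operatorname{Pic}S$ is finite. It remains to identify the limit.

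**Lemma 4.5.1.** *Let $r\ge2$, $\mu(v)\asymp m$, $\|c_1^\perp\|=O(1)$ and $\chi(v)\asymp u$. As $m\to\infty$,*

(a) $\int_v(\#H^1(E)-1)\to0$;

(b) $P(v,1)-P^{\rm sat}(v,1)\to0$.

*Proof.* (a) After twisting by $\omega^{-1}$, we must show that $\int_v(\#W-1)\to0$. Proposition 3.3.1 disposes of the classes that are not small. For a small curve $B\ne0$, let $\psi_B(E)=\#\{\eta:\operatorname{pol}\eta=B\}$. Choose $\gamma_2<\gamma_3<4/3$ and put
$$m_0=\max\big(m^{2/3},(\deg B)^{1/(\gamma_3-1)}\big).$$
Then $m_0=o(m)$, $(\deg B)^2=o(m_0)$ and $m_0^{5/4}=o(m\deg B)$.

Raise $\chi$ one step at a time until reaching a class $v'$ with $\Delta\asymp m_0^2$. Each intermediate class becomes admissible for $\gamma_3$, together with $B$, after twisting by a non-positive multiple of $H$. Such a twist does not decrease $\dim W_B$. So Proposition 4.1.1(a) and (2) give
$$\int_v\psi_B=\int_{v'}\psi_B+O(q^{-m_0}).$$

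Choose $j\asymp m$ so that $v'(-jH)$ has slope $\asymp m_0$ and $\chi=O(m_0)$. Suppose $\psi_B(E)\ne0$, and let $\mathcal S\subset\mathcal Hom(E,\mathcal O_B(B))$ be the subsheaf generated by global sections. It contains a copy of $\mathcal O_B$ and is a quotient of a sum of copies of $\mathcal O_B$. Hence $H^1(\mathcal S(iH))=0$ for all $i\ge i_0$, where $i_0=O(\deg B)$. It follows that
$$\dim W_B(E(-jH))-\dim W_B(E)\ge h^0(\mathcal S(jH))-h^0(\mathcal S(i_0H))\ge cm\deg B$$
for some constant $c>0$. By (6) and Proposition 3.2.1(a) at size $m_0$,
$$\int_{v'}\psi_B\le q^{-cm\deg B+O(m_0^{5/4})}.$$
There are $q^{O(t^2+1)}$ curves of degree at most $t$, so summing over $B$ proves (a).

(b) By Proposition 3.2.1(c),(d), we may assume that $B=\operatorname{div}s$ is small and $\operatorname{len}(E^{\vee\vee}/E)\le u$. By Proposition 4.1.1(b) and convergence in rank $r-1$, we have $P^{\rm sat}((v+n)(-B),1)=O(1)$. So (3) and (4) bound the difference by a constant times
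$$\sum_{B\ne0\text{ small}}\ \sum_{n\le u}q^{(2-r)n-cm\deg B},$$
which tends to zero. ∎

*Proof of Theorem 4.0.1.* For $r\ge2$, twist $v$ as in the lemma. Then
$$\int_v1=\int_v\#H^1+o(1)=P(v,1)+o(1)=P^{\rm sat}(v,1)+o(1)=\int_w1+o(1).$$
The limit in rank $r$ thus equals the limit in rank $r-1$. In rank one it was read off from (3). ∎

## 5. Vector bundles

### 5.1. Stable bundles

**Theorem 5.1.1.** *Let $r\ge2$, $L\in\operatorname{Pic}S$ and $\theta<2/3$. The number of isomorphism classes of geometrically slope-stable bundles on $S$ of rank $r$, determinant $L$ and second Chern number $c_2$ is*
$$q^{\Delta-(r^2-1)\chi(\mathcal O)}\Big(\zeta_S^*(2)\prod_{i=3}^r\zeta_S(i)+O(q^{-\Delta^\theta})\Big)\qquad(c_2\to\infty).$$

*Proof.* At $t=q^{-2r}z$, the series (3) is holomorphic and without zeros for $|z|<q$. Its value at $z=1$ is $\prod_{i>r}\zeta_S(i)$. Inverting (4) and using Theorem 4.0.1 gives the stated formula for $q-1$ times the mass of semistable bundles. A geometrically stable bundle has $q-1$ automorphisms, so it remains to discard the other semistable bundles. Twist $v$ to have size $\sqrt\Delta$.

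A bundle that is not stable over $\mathbb F_q$ has a non-trivial filtration with semistable quotients of equal slope. Put $\delta=\Delta/2r$ and $\delta_i=\Delta_i/2r_i$. By (1), $\sum\delta_i\le\delta$. So in Lemma 3.1.1,
$$\Xi=\sum r_i\delta_i-r\delta\le-\delta+O(1).$$

A stable bundle that is not geometrically stable is geometrically polystable, and its endomorphism ring is $\mathbb F_{q^e}$ with $e\ge2$. It is the direct image of a semistable bundle over $\mathbb F_{q^e}$, whose discriminant is at most $\Delta/e^2$ by (1).

By Proposition 3.2.1(a), both contributions are exponentially small in $\Delta$ relative to the main term. ∎

### 5.2. Restriction to a curve

**Theorem 5.2.1.** *Let $D\subset S$ be a smooth curve, and let $V$ be a rank $r$ bundle on $D$ with $\det V\cong L|_D$. Among the bundles of Theorem 5.1.1, the proportion with $E|_D\cong V$ tends to*
$$\frac1{\#\operatorname{Aut}V}\Big/\sum_{\det V'\cong L|_D}\frac1{\#\operatorname{Aut}V'}.$$

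*Proof.* By Proposition 4.1.1(a), the measures $V\mapsto\int_v1_{E|_D\cong V}$ converge in total variation to a measure $\nu$. We show by induction on $r$ that $\nu(V)\,\#\operatorname{Aut}V$ is independent of the bundle $V$. This is trivial for $r=1$.

Twist by $jH$ as in Lemma 4.5.1. Let $\phi$ be the indicator that $E|_D\cong V(jH)$ and that $s|_D$ vanishes nowhere. Let $p_j$ be the proportion of sections of $V(jH)$ that vanish nowhere. By Möbius inversion, $p_j\to\zeta_D(r)^{-1}>0$. Lemma 4.5.1, applied to $v$ and $v(-D)$, gives
$$P^{\rm sat}(v,\phi)=p_j\,\nu(V)+o(1).$$

On the other hand, the proportion of $\operatorname{Ext}^1_D(V',\mathcal O_D)$ with middle term $V(jH)$ is
$$q^{\chi(V',\mathcal O_D)}\,\frac{\#\operatorname{Aut}V'}{\#\operatorname{Aut}V}\ \#\{s\in H^0(V(jH)):\operatorname{coker}s\cong V'\}.$$
By induction, $\int_w\bar\phi=c_w\,p_j/\#\operatorname{Aut}V+o(1)$, with $c_w$ independent of $V$. Proposition 4.1.1(b) completes the induction.

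Finally, invert (4) as before, using only the points off $D$. This multiplies $\nu$ by a constant, and the theorem follows. ∎

### 5.3. Further comments

(a) For a geometrically ruled surface over a curve $C$, we have $\zeta_S(s)=\zeta_C(s)\zeta_C(s-1)$. The constant of Theorem 4.0.1 then agrees, after fixing the determinant, with the one given by the first pole of Mozgovoy's series [Mo, Theorem 1.1] for sheaves semistable on the generic fibre.

(b) The theorems concern a fixed finite field. They make no assertion about individual Betti numbers or about classes in the Grothendieck ring.

## Appendix A. Restriction to a generic curve

The argument below adapts Langer's pencil method [L1, §3], [L3].

**Proposition A.0.1.** *There is a constant $C_0$ with the following property. If $E$ is a semistable bundle of rank $r$ with $\mu(E)\ge\sqrt{\Delta_+}/r+C_0$, then $H^2(E)=0$ and $h^1(E)\le h^1(E(-rH))$.*

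*Proof.* The first assertion follows from Serre duality. For the second, we may extend the ground field. Embed $S$ by $H$, and let $\Pi$ be the projective space of forms of degree $r$. It suffices to show that $H^1(E|_C)=0$ for the generic curve $C$ cut out by $\Pi$.

The incidence variety $I\subset S\times\Pi$ is the bundle of lines in $M$, the kernel of the evaluation of forms on $S$. The bundle $M(H)$ is generated by the linear syzygies. Hence $\operatorname{Sym}^nM^\vee$ embeds in a sum of copies of $\mathcal O(nH)$.

Let $E'$ be a Frobenius pull-back of $E$, of order $P=p^e$, whose Harder–Narasimhan quotients on $C$ are strongly semistable. Extend this filtration to saturated subsheaves on $I$, with quotients $G_1,\dots,G_n$ of ranks $r_i$. Write
$$\xi_i=c_1(G_i)/r_i-c_1(E')/r=\alpha_i+\beta_if,$$
where $\alpha_i$ comes from $S$ and $f$ is the hyperplane class of $\Pi$. The numbers $t_i=\deg\alpha_i$ are decreasing. Put
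$$t=\max|t_i|,\qquad h=\sqrt{H^2},\qquad T_j=\sum_{i\le j}r_it_i,\qquad B_j=-\sum_{i\le j}r_i\beta_i.$$

Push forward to $S$ the determinant of the $j$-th inclusion. This gives a non-zero map from a line bundle to $\bigwedge^\rho E'\otimes\operatorname{Sym}^{B_j}M^\vee$, where $\rho=\sum_{i\le j}r_i$ and the line bundle has degree $T_j+\rho\mu(E')$. By Theorem 2.1.1(c),
$$T_j\le hB_j+O(P).$$

Now restrict to the surface lying over a generic line in $\Pi$. There $\Delta(G_i)\ge0$ by Theorem 2.1.1(d), and $\xi_i^2\le t_i^2+2rh\beta_it_i$ by the Hodge index theorem. Summation by parts gives
$$\frac{P^2\Delta}{r}\ge-\sum r_i\xi_i^2\ge-\sum r_it_i^2+2rh\sum_{j<n}B_j(t_j-t_{j+1})\ge(2r-1)\sum r_it_i^2-O(Pt).$$
Thus $t/P\le\sqrt{\Delta_+}/r+O(1)$.

Every quotient line bundle of $E|_C$ has degree at least $rh(\mu(E)-t/P)$. For large $C_0$ this exceeds $\deg\omega_C$, so $H^1(E|_C)=0$. ∎

## References

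[AJ] M. F. Atiyah and J. D. S. Jones. Topological aspects of Yang–Mills theory. *Comm. Math. Phys.* 61, 1978.

[CW] I. Coskun and M. Woolf. The stable cohomology of moduli spaces of sheaves on surfaces. *J. Differential Geom.* 121, 2022.

[DKSS] Z. Dvir, S. Kopparty, S. Saraf and M. Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. *SIAM J. Comput.* 42, 2013.

[ES] G. Ellingsrud and S. A. Strømme. On the homology of the Hilbert scheme of points in the plane. *Invent. Math.* 87, 1987.

[GL] F. Ghione and M. Letizia. Effective divisors of higher rank on a curve and the Siegel formula. *Compositio Math.* 83, 1992.

[Go] L. Göttsche. The Betti numbers of the Hilbert scheme of points on a smooth projective surface. *Math. Ann.* 286, 1990.

[HN] G. Harder and M. S. Narasimhan. On the cohomology groups of moduli spaces of vector bundles on curves. *Math. Ann.* 212, 1975.

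[L1] A. Langer. Semistable sheaves in positive characteristic. *Ann. of Math.* 159, 2004.

[L2] A. Langer. Moduli spaces of sheaves in mixed characteristic. *Duke Math. J.* 124, 2004.

[L3] A. Langer. A note on restriction theorems for semistable sheaves. *Math. Res. Lett.* 17, 2010.

[Li] J. Li. The first two Betti numbers of the moduli spaces of vector bundles on surfaces. alg-geom/9504010.

[Ma] S. Mandal. On the stabilization of the Betti numbers of the moduli space of sheaves on $\mathbb P^2$. arXiv:1908.09977.

[Mo] S. Mozgovoy. Invariants of moduli spaces of stable sheaves on ruled surfaces. arXiv:1302.4134.

[OG] K. O'Grady. Moduli of vector bundles on projective surfaces: some basic results. *Invent. Math.* 123, 1996.

[RR] S. Ramanan and A. Ramanathan. Some remarks on the instability flag. *Tôhoku Math. J.* 36, 1984.

[Si] C. L. Siegel. A mean value theorem in geometry of numbers. *Ann. of Math.* 46, 1945.

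[Y1] K. Yoshioka. The Betti numbers of the moduli space of stable sheaves of rank 2 on $\mathbb P^2$. *J. Reine Angew. Math.* 453, 1994.

[Y2] K. Yoshioka. The Betti numbers of the moduli space of stable sheaves of rank 2 on a ruled surface. *Math. Ann.* 302, 1995.
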